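# Estimating the Optimal Cost of General Caching in the Streaming Model

Claude

*Autonomous unpublished manuscript*

## Abstract

Operators of storage systems and content delivery networks judge a cache by the cost that the best offline policy would pay on a recorded trace. The objects in these traces differ widely in size and in the cost of a miss. Existing methods with guarantees for such traces store the trace or the contents of the cache, while the sampling methods used in practice have no worst-case analysis.

In this paper, we show that the optimal cost can be estimated in one pass with $\mathrm{poly}(\log N,1/\varepsilon)$ bits, where $N$ bounds the length of the trace and all sizes and costs. The estimate is accurate to a factor $1+\varepsilon$ in cost and $1+\varepsilon$ in capacity, simultaneously for all capacities that exceed the largest object by a factor of order $1/\varepsilon^2$. Without the slack in capacity, any constant-factor approximation needs polynomial space.

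We first use linear programming duality to reduce to a cache of logarithmic size. The dynamic program for such a cache still has a table of superpolynomial size. We store that table exactly in polylogarithmic space, by naming the cell that it occupies in an arrangement of determinantal hypersurfaces. For constant $\varepsilon$, a second algorithm also achieves polylogarithmic update time.

## 1 Introduction

A cache is usually evaluated by replaying a trace of requests. The cost of the optimal offline policy then tells the operator whether to look for a better eviction rule or to buy more memory. When all objects are alike, this cost is given by Belady's rule [Bel66]. However, web objects differ in size by orders of magnitude [BBH18], and misses in cloud storage have different prices [MK26]. The standard model for these settings is the following.

**Definition 1.1 (General caching).** A *trace* is a sequence of $m$ requests for objects. Object $i$ has a positive integer size $s_i$ and a positive integer cost $c_i$. Gap $t$ is the moment between requests $t$ and $t+1$. A *reuse* is a pair $(a,b)$ of consecutive requests for the same object, and it *covers* the gaps $a,\dots,b-1$.

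A *schedule* for capacity $k$ is a set of *kept* reuses such that the kept reuses covering any one gap have total size at most $k$. A request is a *hit* if it ends a kept reuse, and a *miss* otherwise. We write $\mathrm{OPT}(k)$ for the least total cost of the misses of a schedule.

This definition lets a requested object bypass the cache. Forbidding this changes the required capacity by at most the largest size $s_{\max}$. The case of unit sizes is *weighted paging*, in which objects are called *pages*.

**The streaming model.** The requests arrive one at a time, each with the name, size and cost of its object. A known integer $N\ge2$ bounds $m$ and all names, sizes and costs. The algorithm reads the trace once and is then asked about capacities.

Production traces are long, and the caches under study are large. Practitioners therefore hash the object names, keep a small fraction of the objects, and simulate a proportionally smaller cache [WPGA15, WSAP17]. The analysis in [DHI+15] of small-space algorithms concerns the LRU policy on identical objects. This leaves a basic question.

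> *Can the optimal cost of general caching be approximated using memory much smaller than both the trace and the cache?*

### 1.1 Our Contributions

We answer this question affirmatively. Let $\mathrm{LP}(k)$ be the value of the relaxation in which reuses may be kept fractionally, and let $C_{\rm all}$ be the total cost of all requests.

**Theorem 1.2.** *For every $\varepsilon\in(0,1]$, there is a one-pass algorithm whose estimates $\widehat V(k)$ satisfy the following for all integers $k$ simultaneously, with probability at least $1-1/N$.*

1. *(Relative error) If $k\ge 8s_{\max}/\varepsilon^2$, then*
$$\mathrm{OPT}((1+\varepsilon)k)\le \widehat V(k)\le(1+\varepsilon)\,\mathrm{OPT}(k).$$
*For weighted paging this holds for all $k\ge1$, with $\lceil(1+\varepsilon)k\rceil$ on the left.*
2. *(Miss ratio) If $k\ge 8s_{\max}/\varepsilon^2$, then $|\widehat V(k)-\mathrm{OPT}(k)|\le2\varepsilon C_{\rm all}$.*
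3. *(Fractional optimum) If $k\ge s_{\max}$, then $\mathrm{LP}((1+\varepsilon)k)\le\widehat V(k)\le(1+\varepsilon)\,\mathrm{LP}(k)$.*
4. *(Complexity) The algorithm uses $\mathrm{poly}(\log N,1/\varepsilon)$ bits, including its working space.*

Taking $c_i=1$ or $c_i=s_i$ in item 2 gives the optimal object and byte miss ratio curves for objects of varying size. To our knowledge, no earlier sublinear-space algorithm has a worst-case guarantee for the optimum with unequal sizes or costs.

The update time in Theorem 1.2 is quasi-polynomial. We can make it polylogarithmic at the price of a worse dependence on $\varepsilon$.

**Theorem 1.3.** *Items 1–3 of Theorem 1.2 can be achieved with space, worst-case update time and query time $(\varepsilon^{-1}\log N)^{O(1/\varepsilon)}$.*

Both kinds of slack in item 1 are needed. For large $k$ and unit costs, $\mathrm{OPT}(k)$ is the number of distinct elements, so the space must be $\Omega(1/\varepsilon^2)$ once $N\ge1/\varepsilon^2$ [Woo04]. For the slack in capacity we prove the following.

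**Theorem 1.4.** *Let $\rho\ge1$. Any one-pass algorithm that outputs a value in $[\mathrm{OPT}(k),\rho\,\mathrm{OPT}(k)]$ with probability $2/3$ needs $\Omega(\sqrt k/\rho)$ bits. This holds for unit sizes, unit costs and traces of length $O(\rho k^{3/2})$.*

We do not obtain item 1 when single objects fill a constant fraction of the cache. We also do not obtain update time polynomial in both $\log N$ and $1/\varepsilon$, and we have not optimized the exponents.

### 1.2 Related Work

**Offline and online caching.** Weighted paging is a minimum-cost flow problem [CKPV91]. General caching is strongly NP-hard [CWMX12] and has a $4$-approximation [BBF+01]. Albers, Arora and Khanna [AAK99] round the linear relaxation using extra capacity proportional to $s_{\max}$. Berger, Beckmann and Harchol-Balter [BBH18] use the relaxation as a practical benchmark, and Mandarapu and Kunkunuru [MK26] extend their construction to monetary costs. These methods store the trace.

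Simulating the online algorithm Landlord [You02] with capacity $(1+\varepsilon)k$ gives a one-pass estimate. It is accurate only to a factor $O(1/\varepsilon)$, and it stores every cached object.

**Miss ratio curves in small space.** The closest theoretical work is by Drudi, Harvey, Ingram, Warfield and Wires [DHI+15]. They approximate the LRU curve for identical objects, with additive error in the hit rate and in the capacity. Sampling objects by hashing was proposed for LRU by Waldspurger et al. [WPGA15]. It was extended empirically to other policies, including Belady's rule, in [WSAP17]. Carra and Neglia [CN20] study the large errors that skewed traces cause for this method. Our first step is a version of this sampling.

**Sources of our tools.** Comparing a linear program with a sample of its columns through dual prices is standard in online allocation [DH09, AWY14]. Those analyses assume that no single column matters much, and we make no such assumption about costs. We also use phases as in [ST85], work functions as in [KP95], and the shifting technique [Bak94].

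Encoding optimal values as orders of determinants is the theory of valuated matroids [DW92]. Coester, Koutsoupias and Zbysiński [CKZ26] represent $k$-server work functions in this way, and we do not claim the representation as new. Kratsch and Wahlström [KW20] use linear representations to compress unweighted flow problems. Nelson [Nel18] counts representable matroids through the zero patterns of minors.

### 1.3 Overview of Our Techniques

**Sampling by size.** We cut each object into units and retain a fraction $p$ of them. This leaves a weighted paging instance with capacity about $pk$. One might expect the sample to fail when a few objects carry most of the cost. The dual rules this out. If the dual prices sum to $\Lambda$, then each unit of an object contributes at most $\Lambda$ to either objective, apart from its first request. On the other hand, giving up capacity $\varepsilon k$ raises the optimum by at least $\varepsilon k\Lambda$. The slack in capacity therefore pays for the sampling error once $pk$ is about $\varepsilon^{-2}\log N$. First requests are handled by a distinct elements sketch.

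**A small cache is not yet a small problem.** The sample may still contain polynomially many pages. We reduce these to $P=\mathrm{poly}(\log N,1/\varepsilon)$ live pages by periodically forgetting each class of pages of similar cost. However, the dynamic program for capacity $r$ has $\binom Pr$ entries, which is more than the length of the trace. Storing only recent requests does not help either, since the decision about one expensive page can depend on polynomially many cheap requests.

**Naming the table.** The entries of the table are the orders of the maximal minors of an $r\times P$ polynomial matrix. The polynomials have large degree, so we cannot store the matrix. Instead, we substitute a tiny real number for the variable. The table is then determined by the signs of a fixed family of polynomials at a point of $\mathbb R^{rP}$. The number of sign vectors is only $2^{\mathrm{poly}(P,\log N)}$, and they can be listed in small space. The algorithm stores a position in this list.

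**Separating the cost scales.** When costs lie in a small range, the matrix itself can be stored and updated quickly. For Theorem 1.3, we delete a few bands of costs so that the remaining groups are far apart. From the viewpoint of an expensive group, the cheaper groups are just a convex penalty for occupying space. We pass this penalty upward as artificial requests.

### 1.4 Paper Organization

Section 2 collects the tools that we need. Section 3 proves Theorem 1.2, and Section 4 proves Theorem 1.3. Theorem 1.4 is proved in Appendix A.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and $x_+=\max(x,0)$. Logarithms are in base two.

### 2.1 The Linear Relaxation

Let $w_i=c_i/s_i$. A reuse $I$ inherits the size $s_I$ and the value $w_I$ of its object, and $I\ni t$ means that $I$ covers gap $t$. Let $C$ be the total cost of the first requests to all objects. For real $k\ge0$, define
$$F(k)=\min\Big\{\sum_I s_Iw_I(1-x_I)\ :\ 0\le x_I\le1,\ \ \sum_{I\ni t}s_Ix_I\le k\ \text{ for all }t\Big\}.$$
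Then $\mathrm{LP}(k)=C+F(k)\le\mathrm{OPT}(k)$, and $F$ is convex and nonincreasing.

For unit sizes, the constraint matrix has consecutive ones in each column and is totally unimodular. Thus there is an integral optimum for integer capacities, even if the capacity varies from gap to gap.

**Fact 2.1 (Duality).** *Given prices $\lambda_t\ge0$ on the gaps, let $\Lambda=\sum_t\lambda_t$, let $\lambda(I)$ be the total price of the gaps covered by $I$, and let*
$$d_i=\sum_{\text{reuses }I\text{ of }i}\min(w_i,\lambda(I)).$$
*Then $F(k)\ge\sum_i s_id_i-k\Lambda$. For every $k$ there are prices attaining equality, and an optimal $x$ such that $w_I\le\lambda(I)$ whenever $x_I<1$.*

The reuses of one object cover disjoint sets of gaps, so $0\le d_i\le\Lambda$. We also need a standard rounding argument.

**Lemma 2.2 (Rounding).** *For $\varepsilon\in(0,1]$, we have $\mathrm{OPT}\big((1+\varepsilon/2)k+3s_{\max}/\varepsilon\big)\le\mathrm{LP}(k)$.*

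*Proof.* Let $x$ be optimal and let $\eta=\varepsilon/2$. Group the objects into classes with sizes in $(b/(1+\eta),b]$, for $b=s_{\max}(1+\eta)^{-l}$ and $l\ge0$.

By total unimodularity, each class has an integral solution that costs no more than $x$ does on that class and keeps at most $\lceil\sum_{I\ni t}x_I\rceil$ reuses at each gap $t$. Here the sum is over the class. The load of this solution is at most $(1+\eta)\sum_{I\ni t}s_Ix_I+b$. The values of $b$ sum to at most $s_{\max}(1+\eta)/\eta\le3s_{\max}/\varepsilon$. ∎

### 2.2 Hashing and Distinct Elements

**Theorem 2.3 ([BR94]).** *Let $q\ge4$ be even. If $X$ is a sum of $q$-wise independent random variables in $[0,1]$, then for $a>0$,*
$$\Pr\big[|X-\mathbb EX|\ge a\big]\le8\left(\frac{q\,\mathbb EX+q^2}{a^2}\right)^{q/2}.$$

**Fact 2.4.** *If names and costs are bounded by $\mathrm{poly}(N/\gamma)$, then $C$ can be estimated within a factor $1\pm\gamma$, with probability $0.99$, in space and update time $\mathrm{poly}(\log N,1/\gamma)$.*

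For this it suffices to group the costs by powers of $1+\gamma/3$ and run an amplified distinct elements algorithm [KNW10] on each group.

### 2.3 Sign Vectors

A *sign vector* of polynomials $Q_1,\dots,Q_s$ in $\nu$ variables is a vector $(\mathrm{sgn}\,Q_1(x),\dots,\mathrm{sgn}\,Q_s(x))$ with $x\in\mathbb R^\nu$. The following is the space-bounded form, given by Koiran and Perifel, of an algorithm of Renegar. It is not used for Theorem 1.3.

**Theorem 2.5 ([Ren92, KoP09]).** *Let $Q_1,\dots,Q_s$ have degree at most $d$ and integer coefficients of at most $L$ bits. They have $(sd)^{O(\nu)}$ sign vectors. Given the polynomials in dense form on a read-only tape, a deterministic algorithm lists all sign vectors in working space $\mathrm{poly}(\nu,\log(sd),\log L)$.*

## 3 General Caching in Polylogarithmic Space

In this section, we first reduce general caching to weighted paging with a small cache. We then solve that problem in small space. The reduction uses the following subroutine.

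**Definition 3.1 (Paging estimator).** A *paging estimator* with accuracy $\gamma$ and integer capacity $r\ge1$ reads a weighted paging trace of length at most $M$, with names of $O(\log M)$ bits and costs in $[W]$. With probability $0.99$, it outputs a value $\widetilde V$ with
$$(1-\gamma)\,\mathrm{LP}((1+\gamma)r)\le\widetilde V\le(1+\gamma)\,\mathrm{LP}(r).$$

Set
$$\gamma=\varepsilon/100,\qquad q=2\lceil\log(N+2)\rceil+10,\qquad R=\lceil8q/\gamma^2\rceil.$$
We replace $w_i$ by $\lceil w_iN/\gamma\rceil$ and $c_i$ by $s_i$ times this integer. This multiplies every cost by a factor between $N/\gamma$ and $(1+\gamma)N/\gamma$. We may thus assume that each $w_i$ is an integer at most $W=\lceil N^2/\gamma\rceil$. We undo the scaling at the end.

---

**Algorithm 1: Estimating the optimal cost**

*Processing.* Maintain an estimate $\widehat C$ of $C$ by Fact 2.4. For each level $j=0,\dots,\lceil2\log N\rceil$:

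1. Draw $q$-wise independent uniform values $U_i\in\{0,\dots,2^j-1\}$, and let $Z_i=\lfloor(s_i+U_i)/2^j\rfloor$.
2. On a request for $i$, stop the level permanently if $s_i>2^{j+1}R$. Otherwise append requests for the pages $(i,1),\dots,(i,Z_i)$, each of cost $w_i$, to a trace $\pi_j$.
3. Run a paging estimator on $\pi_j$ for each capacity $r\in[3R]$. Also maintain an estimate $\widehat{C'}$ of the cost $C'$ of the first requests in $\pi_j$.

*Query for $k$.*

4. If $k<2R$, set $j=0$ and $r=k$. Otherwise choose $j$ with $R\le k/2^j<2R$, and set $r=\lceil(1+\gamma)^2k/2^j\rceil$.
5. Let $\widetilde V$ be the output for capacity $r$ at level $j$. Return $Y=\widehat C+2^j(\widetilde V-\widehat{C'})$.

---

Since $\mathrm{LP}$ is constant from $N^2$ on, we assume $k\le N^2$. A query with $k\ge s_{\max}$ uses a level that has not been stopped. At such a level $Z_i\le2R$, so $\pi_j$ has length at most $M=2RN$.

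### 3.1 Accuracy of the Sample

Fix a level $j$ and let $p=2^{-j}$. Then $\mathbb EZ_i=ps_i$ and $Z_i-\lfloor ps_i\rfloor\in\{0,1\}$. Let $F'$ be the relaxation of the original trace with each $s_i$ replaced by $Z_i$ and each $w_i$ unchanged.

**Lemma 3.2 (The sample is a paging trace).** *For every real $r\ge0$, the relaxation of $\pi_j$ has value $C'+F'(r)$.*

*Proof.* Given a solution for $\pi_j$, average it over the $Z_i$ pages of each object. This gives a solution for $F'$ of the same cost.

Conversely, give each page the values of its object. Consider a gap of $\pi_j$ inside the batch produced by request $t$. Its load is a convex combination of the loads at the original gaps $t-1$ and $t$, where a nonexistent gap has load zero. All other gaps have their original loads. ∎

**Lemma 3.3 (Concentration).** *Let $a_i\in[0,A]$ be fixed and let $\mu=p\sum_is_ia_i$. Except with probability $8\cdot2^{-q}$,*
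$$\Big|\sum_iZ_ia_i-\mu\Big|\le\gamma\max(\mu,RA).$$

*Proof.* Assume $A>0$, and let $\theta=\max(\mu/A,R)$, so that $\theta\ge q$. The sum $\sum_i(Z_i-\lfloor ps_i\rfloor)a_i/A$ has mean at most $\theta$. Theorem 2.3 with $a=\gamma\theta$ bounds the failure probability by $8(2q/(\gamma^2\theta))^{q/2}\le8\cdot2^{-q}$. ∎

We now compare the two relaxations. The comparison does not depend on the range of the costs.

**Lemma 3.4 (Sampling preserves the optimum).** *Fix $k_2\ge k$ with $pk\ge R$. With probability at least $0.99$,*
$$F'\big((1+\gamma)^2pk\big)\le(1+\gamma)\,pF(k)\qquad\text{and}\qquad F'\big((1-\gamma)pk_2\big)\ge(1-\gamma)\,pF(k_2).$$

*Proof.* We apply Lemma 3.3 at most $m+1$ times. The total failure probability is at most $8(m+1)2^{-q}\le0.01$.

For the first inequality, let $k_1=(1+\gamma)k$. Take $x$ and $\lambda$ from Fact 2.1 for capacity $k_1$, and use $x$ as a solution for $F'$. The load at each gap has mean at most $pk_1$. By Lemma 3.3 with $A=1$, every load is at most $(1+\gamma)pk_1$.

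The cost of this solution is $\sum_iZ_iy_i$, where $y_i=w_i\sum_{I\text{ of }i}(1-x_I)$. Its mean is $pF(k_1)$. Since $w_i\le\lambda(I)$ whenever $x_I<1$, we have $y_i\le d_i\le\Lambda$. Lemma 3.3 and $R\le pk$ give
$$\sum_iZ_iy_i\le(1+\gamma)\,p\,\big(F(k_1)+\gamma k\Lambda\big).$$
Using the same prices at capacity $k$ gives $F(k)\ge F(k_1)+\gamma k\Lambda$, and the first inequality follows.

For the second inequality, take optimal prices for capacity $k_2$. The mean of $\sum_iZ_id_i$ is $p(F(k_2)+k_2\Lambda)\ge R\Lambda$, and each $d_i\le\Lambda$. By Lemma 3.3, the sum is at least $1-\gamma$ times its mean. Applying Fact 2.1 to the sample gives
$$F'\big((1-\gamma)pk_2\big)\ge\sum_iZ_id_i-(1-\gamma)pk_2\Lambda\ge(1-\gamma)\,pF(k_2).\qquad∎$$

**Lemma 3.5 (Accuracy of one run).** *Fix $k\ge s_{\max}$ and let $k_2=(1+6\gamma)k$. With probability at least $3/4$,*
$$(1-21\gamma)\,\mathrm{LP}(k_2)\le Y\le(1+21\gamma)\,\mathrm{LP}(k).$$

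*Proof.* We claim that with probability $0.99$,
$$F'(r)\le(1+\gamma)pF(k)\qquad\text{and}\qquad F'((1+\gamma)r)\ge(1-\gamma)pF(k_2).$$
For $j=0$ this is immediate, since $F'=F$. For $j\ge1$, we have $r\le(1+3\gamma+\gamma^2)pk$, and hence $(1+\gamma)r\le(1-\gamma)pk_2$. The claim then follows from Lemma 3.4.

Since $\mathbb EC'=pC$, we have $C'\le10pC$ with probability $0.9$. Each of the three subroutines succeeds with probability $0.99$. On all these events, Lemma 3.2 gives
$$(1-\gamma)^2F(k_2)-20\gamma C\le\frac{\widetilde V-\widehat{C'}}p\le(1+\gamma)^2F(k)+20\gamma C.$$
Adding $\widehat C\in[(1-\gamma)C,(1+\gamma)C]$ completes the proof. ∎

### 3.2 Weighted Paging with a Small Cache

It remains to construct a paging estimator. We first bound the number of pages that it must remember.

A *slot trace* is a sequence of requests $(v_t,g_t)$, with a slot $v_t\in[P]$ and a *charge* $g_t\ge0$. The first request to each slot has charge zero. Slots have unit size, and a schedule pays $g_b$ for each reuse $(a,b)$ of a slot that it does not keep. The least total charge is convex in the capacity, as in Section 2.1.

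We convert a paging trace into a slot trace as follows. Class $l$ consists of the pages with cost in $[2^l,2^{l+1})$. It owns a table of $K=\lceil(1+2/\gamma)r\rceil$ slots, so $P=K(\lfloor\log W\rfloor+1)$.

- If the requested page is in its table, we emit its slot, with the cost of the page as the charge.
- Otherwise, we first empty the table if it is full, which starts a new *phase* of the class. We place the page in a free slot, emit that slot with charge zero, and add the cost of the page to a counter $C^*$.

**Lemma 3.6 (Few live pages).** *Let $F^*$ be the least total charge of the slot trace at capacity $r$. Then $\mathrm{OPT}(r)\le C^*+F^*\le(1+\gamma)\,\mathrm{OPT}(r)$.*

*Proof.* The quantity $C^*+F^*$ is the optimum over schedules that keep no reuse joining two phases of a class. This gives the first inequality.

Now take an optimal schedule and a phase of class $l$ that is followed by another phase. It contains $K$ distinct pages. If the first request in the phase to one of them is a hit, then its reuse covers the gap just before the phase. Hence there are at most $r$ such hits, and the misses in the phase cost at least $2^l(K-r)\ge2^{l+1}r/\gamma$.

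The kept reuses that leave the phase all cover the gap just before the next phase. Dropping them costs at most $2^{l+1}r$. Summing over all phases gives the second inequality. ∎

Consider a slot trace with integer charges at most $D$, where $D\ge1$ and $1\le r\le P$. Below, $X$ and $X'$ range over the $r$-subsets of $[P]$. Define the *work function* by $f_0=0$ and
$$f_t(X)=\min_{X'}\Big\{f_{t-1}(X')+g_t\,|X'\setminus\{v_t\}|+D\,|X\setminus(X'\cup\{v_t\})|\Big\}.\tag{1}$$

**Lemma 3.7 (Work function).** *The least total charge of the first $t$ requests is $\min f_t-(r-1)\sum_{s\le t}g_s$. Moreover, $\max f_t-\min f_t\le rD$ and $0\le f_t\le2rDt$.*

*Proof.* The two bounds are immediate from (1). The displayed difference is the minimum, over sequences $X_0,\dots,X_t$, of a cost with two kinds of terms. The sequence pays $g_s$ if $v_s\notin X_{s-1}$, and it pays $D$ for each slot other than $v_s$ that enters at time $s$.

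Given a schedule, choose $X_0$ arbitrarily. Inductively choose $X_s\subseteq X_{s-1}\cup\{v_s\}$ to contain the slots of the kept reuses covering gap $s$. This sequence pays no more than the schedule.

Conversely, given a sequence, keep a reuse $(a,b)$ if its slot belongs to all of $X_a,\dots,X_{b-1}$. For any other reuse, either the slot is missing from $X_{b-1}$, or it enters at a time strictly between $a$ and $b$. The sequence pays $g_b$ in the first case and $D\ge g_b$ in the second. Distinct reuses are assigned distinct payments. ∎

Let $\mathbb F$ be a field. The *order* of a nonzero Laurent series in $z$ is its least exponent. An $r\times P$ matrix $A$ over $\mathbb F[z]$ *represents* $f$ if $\det A_X$ has order $f(X)$ for every $X$. Here $A_X$ consists of the columns in $X$. A Vandermonde matrix with distinct nodes represents $f_0$.

For the request $(v,g)=(v_t,g_t)$, define a $P\times P$ matrix $T$ by
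$$T_{uu'}=\xi_{uu'}z^{e(u,u')},\qquad e(u,u')=g\cdot\mathbf 1[u\ne v]+D\cdot\mathbf 1[u'\notin\{u,v\}].$$

**Lemma 3.8 (Matrix update).** *Suppose that $A$ represents $f_{t-1}-a$ for a constant $a$. Let the $\xi_{uu'}$ be independent and uniform in a finite set $S\subseteq\mathbb F$. Then $AT$ represents $f_t-a$, except with probability $r2^P/|S|$.*

*Proof.* By the Cauchy–Binet formula,
$$\det(AT)_X=\sum_{X'}\ \sum_{\text{bijections }\phi:X'\to X}\pm\det A_{X'}\prod_{u\in X'}\xi_{u\phi(u)}z^{e(u,\phi(u))}.$$
The minimum of $\sum_ue(u,\phi(u))$ over $\phi$ is $g|X'\setminus\{v\}|+D|X\setminus(X'\cup\{v\})|$. It is attained by any bijection that fixes $X\cap X'$. Thus the least order of a summand is $f_t(X)-a$.

Distinct pairs $(X',\phi)$ give distinct monomials in $\xi$. The coefficient of $z^{f_t(X)-a}$ is therefore a nonzero polynomial of degree $r$ in $\xi$. The Schwartz–Zippel lemma and a union bound over $X$ finish the proof. ∎

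We can now maintain the whole work function in space logarithmic in the charges.

**Lemma 3.9 (Naming the work function).** *For a slot trace of length at most $M$, the least total charge can be computed exactly by a deterministic one-pass algorithm using $\mathrm{poly}(P,\log M,\log D)$ bits.*

*Proof.* Let $E=2^{6P^3M}$, $\beta=2^{13P^3M}$ and $G=2rDM$. For an $r\times P$ matrix $B$ of real variables, consider the polynomials
$$Q_{X,h}(B)=\beta^{2h-1}(\det B_X)^2-1,\qquad h\in[G].$$
This family does not depend on the trace. We *decode* a sign vector as the function that maps $X$ to the number of $h$ for which $Q_{X,h}$ is negative.

*Every $f_t$ is the decoding of a sign vector.* Start from the Vandermonde matrix with nodes $1,\dots,P$ over $\mathbb Q$. Apply Lemma 3.8 repeatedly with $S=[r2^{P+1}]$. Each application succeeds with positive probability, so some matrix $A$ over $\mathbb Z[z]$ represents $f_t$.

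Measure a polynomial by the sum of the absolute values of its coefficients. The entries of $A$ have measure at most $P^r(Pr2^{P+1})^M$. Since $r\le P$, each $r\times r$ minor has measure at most $E$.

Let $B=A(1/\beta)$. The lowest coefficient of $\det A_X$ is a nonzero integer, so
$$\tfrac12\le1-E/\beta\le\beta^{f_t(X)}|\det B_X|\le E.$$
As $E^2<\beta$, it follows that
$$\beta^{-2f_t(X)-1}<(\det B_X)^2<\beta^{-2f_t(X)+1}.$$
Hence $Q_{X,h}(B)<0$ exactly when $h\le f_t(X)$.

*Decoding takes little space.* The family has $rP$ variables, degree $2r$ and at most $2^PG$ members. Its coefficients have $\mathrm{poly}(P,M,D)$ bits. Any bit of its dense description can be computed in space $\mathrm{poly}(P,\log M,\log D)$: we expand the squared determinant over pairs of permutations, and multiplication by a power of $\beta$ is a shift.

We can therefore run the algorithm of Theorem 2.5 in this space, recomputing its input bits on demand. A position $\iota$ in its output list also has this many bits. Given $\iota$ and $X$, we find the decoded value at $X$ by rerunning the algorithm and counting the relevant negative signs.

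*The streaming algorithm.* We store $\sum_{s\le t}g_s$ and a position whose decoding is $f_t$. On a new request, we try every position $\iota'$. For each $X$, we compare the decoding of $\iota'$ at $X$ with the right side of (1), which we evaluate from the stored position. Some $\iota'$ passes all comparisons, and we store it. The initial position is found in the same way. Lemma 3.7 gives the answer. ∎

### 3.3 Proof of Theorem 1.2

Lemmas 3.6 and 3.9, with $D=W$, give a paging estimator that uses $\mathrm{poly}(r,1/\gamma,\log M,\log W)$ bits. Algorithm 1 runs $O(R\log N)$ such estimators with $r\le3R$. Each hash function takes $O(q\log N)$ bits. We run $O(\log N)$ independent copies of Algorithm 1, which proves item 4.

To answer a query, we take the median of the copies, divide it by $1-21\gamma$, and undo the scaling of the costs. By Lemma 3.5, a Chernoff bound and a union bound over $k\le N^2$, with probability $1-1/N$ all $k\ge s_{\max}$ satisfy
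$$\mathrm{LP}((1+0.06\varepsilon)k)\le\widehat V(k)\le\frac{(1+\gamma)(1+21\gamma)}{1-21\gamma}\,\mathrm{LP}(k)\le(1+\varepsilon)\,\mathrm{LP}(k).$$
This proves item 3. By integrality, it also proves the statement on weighted paging.

Now let $k\ge8s_{\max}/\varepsilon^2$. Then
$$(1+\varepsilon/2)(1+0.06\varepsilon)k+3s_{\max}/\varepsilon\le(1+\varepsilon)k,$$
so Lemma 2.2 gives item 1.

For item 2, multiplying a fractional solution by $\theta\le1$ raises its cost by at most $(1-\theta)C_{\rm all}$. Together with Lemma 2.2, this gives
$$\mathrm{OPT}(k)\le\mathrm{LP}((1-\varepsilon)k)\le\mathrm{LP}((1+\varepsilon)k)+2\varepsilon C_{\rm all}\le\widehat V(k)+2\varepsilon C_{\rm all}.$$
In the other direction, $\widehat V(k)\le(1+\varepsilon)\mathrm{OPT}(k)\le\mathrm{OPT}(k)+\varepsilon C_{\rm all}$. ∎

## 4 Faster Update Time

In this section, we replace the paging estimator by a faster one. The rest of Algorithm 1 is unchanged. We begin with small charges, for which the matrix can be stored explicitly.

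**Lemma 4.1 (Small charges).** *For a slot trace of length at most $M$ with charges in $\{0,\dots,D\}$, the least total charge of every prefix can be computed exactly, with failure probability $\delta$, in space and update time $\mathrm{poly}(P,D,\log(M/\delta))$.*

*Proof.* Use a finite field with between $rM2^P/\delta$ and twice that many elements. We store $\min f_t$ and a matrix of polynomials of degree at most $rD$ that represents $f_t-\min f_t$.

On a request, we form $A'=AT$ with fresh random coefficients. By Lemma 3.8, all these steps succeed with probability $1-\delta$.

Next we find a minor of $A'$ of least order. Start with any $X$. By Cramer's rule, an entry of $(A'_X)^{-1}A'$ of negative order identifies a column exchange that lowers the order of $\det A'_X$. By Lemma 3.7, there are at most $rD$ exchanges. When no such entry remains, all entries are power series, and so $X$ has least order.

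This order gives the new value of $\min f_t$. The minors of $(A'_X)^{-1}A'$ have orders $f_t-\min f_t\le rD$, so reducing its entries modulo $z^{rD+1}$ preserves these orders. All computations are linear algebra with polynomials of degree $\mathrm{poly}(r,D)$. If a determinant vanishes or the bound on exchanges is exceeded, we abort. ∎

Let $P$ be as in Lemma 3.6, and set
$$P'=P+r,\qquad H=\lfloor\log W\rfloor+2,\qquad J=\lceil1/\gamma\rceil+1.$$
Let $B$ be the least power of two with $B\ge18r^2P'H/\gamma$. *Band* $i$ consists of the pages with cost in $[B^i,B^{i+1})$. For $o\in\{0,\dots,J-1\}$, let $\mathrm{LP}_o$ be the relaxation after all bands $i\equiv o\pmod J$ are deleted. Deleted requests remain as blank steps.

**Lemma 4.2 (Deleting bands).** *We have $(1-\gamma)\,\mathrm{LP}((1+\gamma)r)\le\max_o\mathrm{LP}_o(r)\le\mathrm{LP}(r)$.*

*Proof.* Deleting pages cannot increase the optimum. For the lower bound, let $\theta=1-1/J$ and take optimal prices for capacity $r/\theta\le(1+\gamma)r$. Each page survives for a fraction $\theta$ of the offsets. By Fact 2.1, the average of $\mathrm{LP}_o(r)$ is at least
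$$\theta\Big(C+\sum_id_i\Big)-r\Lambda=\theta\,\mathrm{LP}(r/\theta).\qquad∎$$

Fix $o$ and let $b_\ell=B^{o+(\ell-1)J}$. The surviving pages fall into groups $\ell\in[H]$, where group $\ell$ has costs in $[Bb_{\ell-1},b_\ell)$. We convert the surviving trace into a slot trace as in Lemma 3.6. We then round each cost in group $\ell$ up to a multiple of $b_{\ell-1}$, both in the charges and in $C^*$. This increases costs by a factor at most $1+1/B$.

A *probe* of order $j\in[r]$ and charge $b$ requests $j$ auxiliary slots with charge zero, and then requests them again with charge $b$. With $\kappa$ units of free capacity, its least total charge is $b(j-\kappa)_+$. Each level below has its own $r$ auxiliary slots.

Any convex nonincreasing function $\varphi$ on $\{0,\dots,r\}$ can be written as
$$\varphi(\kappa)=\varphi(r)+\sum_{j=1}^r\alpha_j\,(j-\kappa)_+,\qquad\alpha_j\ge0.\tag{2}$$
Here $\alpha_j=\varphi(j-1)-2\varphi(j)+\varphi(j+1)$ for $j<r$, and $\alpha_r=\varphi(r-1)-\varphi(r)$.

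---

**Algorithm 2: Fast paging estimator for offset $o$**

At each step $t$, do the following for the levels $\ell=1,\dots,H$ in order.

1. Append request $t$ to a slot trace $\tau_\ell$ if it belongs to group $\ell$. Then append the probes that level $\ell-1$ issued in this step, if $\ell>1$.
2. For $\kappa=0,\dots,r$, compute the least total charge $F_\ell(0,t;\kappa)$ of $\tau_\ell$ so far. Use Lemma 4.1 with charges measured in units of $b_{\ell-1}$, so that $D=B^J$.
3. Let $\alpha_j(t)$ be the coefficients (2) of $F_\ell(0,t;\cdot)$, and let $n_j(t)=\max_{s\le t}\lfloor\alpha_j(s)/b_\ell\rfloor$.
4. For each $j\in[r]$, issue $n_j(t)-n_j(t-1)$ probes of order $j$ and charge $b_\ell$.

After the last step $t^*$, let $\ell^*$ be the highest group that occurred. Return $C^*+\sum_{\ell\le\ell^*}F_\ell(0,t^*;r)$, or $0$ if no group occurred.

---

For $\kappa=0$, the least total charge is simply the sum of the charges. We analyze the algorithm assuming that all computations in line 2 are correct.

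Fix a level $\ell$ and write $b=b_\ell$. Let $F_\ell(s,t;\kappa)$ be the least total charge of the reuses of $\tau_\ell$ that have both ends in steps $s+1,\dots,t$. At most $P'$ reuses cross any boundary between steps, and each has charge at most $b$. Hence
$$0\le F_\ell(0,t;\kappa)-F_\ell(0,s;\kappa)-F_\ell(s,t;\kappa)\le P'b.\tag{3}$$
The coefficients (2) of $F_\ell(s,t;\cdot)$ are nonnegative. So (3) gives $\alpha_j(t)\ge\alpha_j(s)-2P'b$ for $s\le t$, and therefore
$$|b\,n_j(t)-\alpha_j(t)|\le2P'b.\tag{4}$$

Let $\tau'_\ell$ be the trace of probes issued by level $\ell$. Let $\chi_\ell$ be the trace of all groups above $\ell$. We consider schedules $\mathcal S$ for $\chi_\ell$ that keep no reuse of charge zero. Let $\mathrm{cost}(\mathcal S)$ be the total cost of the misses of $\mathcal S$, including those counted in $C^*$. Let $\Phi(\tau\mid\mathcal S)$ be the least total charge of a trace $\tau$ in the capacity that $\mathcal S$ leaves free.

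**Lemma 4.3 (Probes replace the cheaper groups).** *If $\ell<\ell^*$, then for every $\mathcal S$,*
$$\big|\Phi(\tau_\ell\mid\mathcal S)-\Phi(\tau'_\ell\mid\mathcal S)-F_\ell(0,t^*;r)\big|\le\frac\gamma H\,\mathrm{cost}(\mathcal S).$$

*Proof.* Split the steps into maximal pieces $(t_{i-1},t_i]$ on which the free capacity is a constant $\kappa_i$. The free capacity changes only where a maximal chain of kept reuses of a page begins or ends. Every such chain begins with a miss.

There is at least one miss, because $\chi_\ell$ is nonempty, and every miss costs at least $Bb$. The number of pieces is therefore at most $3\,\mathrm{cost}(\mathcal S)/(Bb)$.

We now make three replacements.

- Replace $\Phi(\tau_\ell\mid\mathcal S)$ by $\sum_iF_\ell(t_{i-1},t_i;\kappa_i)$. This ignores only reuses that cross a boundary, so the error is at most $P'b$ per piece.
- Replace each term by $F_\ell(0,t_i;\kappa_i)-F_\ell(0,t_{i-1};\kappa_i)$. By (3), the error is at most $P'b$ per piece.
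- Expand these values by (2) and replace $\alpha_j$ by $b\,n_j$. By (4), the error is at most $4r^2P'b$ per piece.

The terms $F_\ell(0,\cdot\,;r)$ telescope, and we are left with
$$F_\ell(0,t^*;r)+\sum_i\sum_jb\,\big(n_j(t_i)-n_j(t_{i-1})\big)(j-\kappa_i)_+.$$
The double sum equals $\Phi(\tau'_\ell\mid\mathcal S)$. The total error is at most $18r^2P'\,\mathrm{cost}(\mathcal S)/B$, which gives the lemma. ∎

**Lemma 4.4 (Few probes).** *In each step, each level issues at most $2B$ requests.*

*Proof.* We show by induction on $\ell$ that the charges issued by level $\ell$ in one step total at most $Bb_\ell$. By the induction hypothesis, the charges that $\tau_\ell$ receives in one step total at most $b_\ell+Bb_{\ell-1}\le2b_\ell$.

By (2), we have $\sum_jj\,\alpha_j(t)=F_\ell(0,t;0)-F_\ell(0,t;r)$. This quantity therefore increases by at most $2b_\ell$ in one step. By (4), the issued charge $b_\ell\sum_jj\,(n_j(t)-n_j(t-1))$ is at most $(2+4r^2P')b_\ell\le Bb_\ell$. Half of the issued requests have charge $b_\ell$, so the lemma follows. ∎

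**Proof of Theorem 1.3.** Define
$$\Psi_\ell=C^*+\sum_{i<\ell}F_i(0,t^*;r)+\big(\text{least total charge of }\tau_\ell\cup\chi_\ell\text{ at capacity }r\big).$$
By Lemma 3.6 and the rounding, $\Psi_1$ lies between $\mathrm{LP}_o(r)$ and $(1+\gamma)^2\mathrm{LP}_o(r)$. The output of Algorithm 2 is $\Psi_{\ell^*}$.

For $\ell<\ell^*$, we have $\tau_{\ell+1}\cup\chi_{\ell+1}=\tau'_\ell\cup\chi_\ell$. Thus $\Psi_\ell$ and $\Psi_{\ell+1}$ are minima of two objectives over the same schedules $\mathcal S$. Both objectives are at least $\mathrm{cost}(\mathcal S)$. By Lemma 4.3, they differ by at most $(\gamma/H)\,\mathrm{cost}(\mathcal S)$. Hence $\Psi_\ell$ and $\Psi_{\ell+1}$ are within a factor $1+\gamma/H$ of each other, and $\Psi_{\ell^*}$ is within a factor $e^\gamma$ of $\Psi_1$.

We run Algorithm 2 for all offsets and return the largest output. By Lemma 4.2, it lies between $e^{-\gamma}(1-\gamma)\mathrm{LP}((1+\gamma)r)$ and $e^\gamma(1+\gamma)^2\mathrm{LP}(r)$. Running with $\gamma/4$ in place of $\gamma$ gives a paging estimator.

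We use $JHr$ instances of Lemma 4.1, each with failure probability $1/(100JHr)$. By Lemma 4.4, each receives at most $2B+1$ requests per step. The space and update time are thus
$$\mathrm{poly}(B^J,\log M)=(\varepsilon^{-1}\log N)^{O(1/\varepsilon)}.$$
Algorithm 1 sends at most $2R$ requests to each estimator per update. The rest of the proof is as in Section 3.3. ∎

## A Necessity of the Slack in Capacity

In the Gap-Hamming problem, Alice and Bob hold $x,y\in\{0,1\}^d$. They must decide whether the Hamming distance $\Delta$ is at most $d/2-\sqrt d$ or greater than $d/2+\sqrt d$. Any randomized protocol with error $1/3$ communicates $\Omega(d)$ bits, regardless of the number of rounds [CR12].

**Proof of Theorem 1.4.** Let $k$ be large and let $d=2\lfloor k/3\rfloor$, so that $3d/2\le k\le3d/2+2$. In one *round*, Alice requests the pages $(j,x_j)$ for $j\in[d]$, and then Bob requests the pages $(j,y_j)$. A round contains $d+\Delta$ distinct pages. The trace consists of $T=\lceil3\rho k/\sqrt d\rceil$ rounds.

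If $\Delta\le d/2-\sqrt d$, then all pages fit in the cache and $\mathrm{OPT}(k)\le k$.

If $\Delta>d/2+\sqrt d$, then each round has at least $k+\sqrt d/2$ distinct pages. At most $k$ of their first requests in the round are hits, since the corresponding reuses all cover the gap before the round. Hence $\mathrm{OPT}(k)\ge T\sqrt d/2>\rho k$.

A $\rho$-approximation distinguishes the two cases. If it uses $S$ bits, the players can simulate it by exchanging its memory at most $2T$ times. Thus $2TS=\Omega(d)$, which gives $S=\Omega(\sqrt k/\rho)$. ∎
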